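\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fh}{\mathfrak h}
\newcommand{\sa}{\mathsf a}
\newcommand{\sT}{\mathsf T}
\newcommand{\ff}{\mathsf f}
\newcommand{\ep}{\epsilon}
\newcommand{\Wo}{\mathcal W^{\rm out}}
\newcommand{\Wi}{\mathcal W^{\rm in}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The Quantum Sine-Gordon model on a light ray\\
\Large Vacuum, particles and the exact S-matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
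\maketitle

\begin{abstract}
We consider the massless Sine-Gordon model with interaction $\cos a\Phi$ on Minkowski space, for $a^2<8\pi/3$ and any value of the coupling constant. We construct its Poincar\'e invariant vacuum and show that the lowest positive mass is an isolated eigenvalue. This mass shell carries a particle, the first breather, whose Haag-Ruelle scattering is elastic and factorizes, for all energies and particle numbers. We prove that the two-body amplitude is $(\sinh\theta+i\sin\pi\xi)/(\sinh\theta-i\sin\pi\xi)$ with $\xi=a^2/(8\pi-a^2)$.
\end{abstract}

\section{Introduction}

The algebraic approach divides the construction of an interacting quantum field theory into a local part, the net of observables, and a global part, the vacuum and its particles. For the massless Sine-Gordon model the local part is understood in the ultraviolet finite regime $a^2<4\pi$. Bahns and Rejzner \cite{BR} proved that the Epstein-Glaser $S$-matrix with a spacetime cutoff and the interacting current are summable, and with Fredenhagen \cite{BFR} they obtained a Haag-Kastler net. The second paper names the existence of a vacuum as the main open problem. Both ask whether the physical $S$-matrix factorizes.

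The expected answer dates from the 1970s \cite{AK,STF,ZZ}. The lightest neutral particle should scatter without production, with the two-body amplitude
\begin{equation}\label{eq:S}
S(\theta)=\frac{\sinh\theta+i\sin\pi\xi}{\sinh\theta-i\sin\pi\xi}\,,\qquad \xi=\frac{a^2}{8\pi-a^2}\,.
\end{equation}
To our knowledge, neither this formula nor factorization has been proved from the Lagrangian. The Euclidean infinite volume limit exists \cite{FP}, and exponential clustering is known for small $a$ \cite{Ya} and at the free fermion point \cite{BW}. The higher currents, on which the usual argument for factorization rests \cite{Pa}, have been renormalized order by order \cite{Za}. The inverse scattering construction of \cite{Le} and the form factor program (see \cite{KS} for recent work) take the $S$-matrix as their input. The Federbush model has been solved rigorously \cite{Ru}, but its scattering phases do not depend on the energy.

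Here we start from the $S$-matrix of \cite{BR} and prove factorization and \eqref{eq:S} for all $a^2<8\pi/3$ (Theorem~\ref{thm:main}). On the way we construct the vacuum and prove a lower and an upper mass gap. We use no auxiliary mass, no cluster expansion and no bootstrap assumption.

The main tool is the quantum Lax connection. Its Wilson lines were introduced by Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ}, and their flatness in the perturbed theory was studied formally in \cite{BLZ,BuR}. Along a light ray, such a line describes a spin coupled to a free current, as in the anisotropic Kondo model, whose scattering amplitudes were predicted in \cite{LSS}. We show that this system has a ground state and obtain from it unitary Jost operators. They are a rigorous version of the objects in \cite{Lu,JM}. Their transition operators are of the type studied by Longo and Witten \cite{LW}, so their joint spectrum consists of inner functions. Fusion \cite{KRS} restricts the zeros of these functions, and this gives the mass gaps. Finally, a Wilson line in an indecomposable module creates a particle, like the operator $B$ of \cite{STF}, and we compare it with the Haag-Ruelle creation operators. The physical Hilbert space turns out to be the Fock space of one light ray, as is assumed in light-front quantization \cite{Bu}.

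Section~\ref{sec:free} collects facts about the free field. In Section~\ref{sec:model} we define the model and state the theorem. Section~\ref{sec:jost} is devoted to the Jost operators, Section~\ref{sec:vac} to the vacuum and the spectrum, and Section~\ref{sec:S} to scattering. Some matrix calculations are deferred to the appendix.

\section{The framework: the free field on a light ray}\label{sec:free}

Throughout, $\hbar=1$ and
\[
h=\frac{a^2}{8\pi}\in(0,\tfrac13),\qquad q^r=e^{i\pi hr},\qquad \gamma=\frac{\pi\xi}2=\frac{\pi h}{2(1-h)}<\frac\pi4\,.
\]
The chiral field is $\varphi(x)=\int_0^\infty\sqrt{2h/k}\,(\sa(k)e^{-ikx}+{\rm h.c.})\,dk$. We use the Weyl operators $e^{i\varphi(\varrho)}$ with $\int\varrho\in\frac12\mathbb Z$. The state $\omega_0$ is the Fock vacuum on those with $\int\varrho=0$ and vanishes on the others. Its GNS space is $\cH=\bigoplus_{n\in\frac12\mathbb Z}\cH_n$, with vacuum vector $\Omega$ and charge operator $Q$. The charge density is $j=\varphi'/4\pi h$, and $j^-$ is its annihilation part. Translations are given by $U(x)=e^{ixP}$ and $\alpha_x=\Ad U(x)$, where $P=4\pi h\int j^-(x)^*j^-(x)dx$. The dilation $x\mapsto e^tx$ is implemented by $D(t)$. The vertex operators $V_\pm(x)={:}e^{\pm i\varphi(x)}{:}$ have charge $\pm1$ and dimension $h$, and for total charge zero
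\begin{equation}\label{eq:corr}
\omega_0\big(V_{\ep_1}(x_1)\cdots V_{\ep_n}(x_n)\big)=\prod_{k<l}\big(i(x_k-x_l)+0\big)^{2h\ep_k\ep_l}.
\end{equation}
This is locally integrable by the Cauchy determinant estimate \cite{BR}. The antiunitary reflection $\Theta$ fixes $\Omega$ and maps $V_\ep(x)$ to $V_\ep(-x)$.

\begin{lem}\label{lem:V}
For an interval $I$, $V_\ep(I)\doteq\int_IV_\ep(x)dx$ has norm $C|I|^{1-h}$. For Schwartz $f$, $V_\ep(f)$ is bounded. The form $V_\ep(0)$ is $P$-bounded with relative bound zero.
\end{lem}
\begin{proof}
We use a familiar trick, cf.\ \cite{Re}. If $V'$ is the vertex operator of dimension $\frac12-h$, then $V\otimes V'$ is a free Fermi field. Taking the matrix element $(1-ix)^{2h-1}$ of $V'(x)$ gives $\|V_\ep(f)\|\le C\|(1+|x|)f\|_2$. The first claim follows by scaling. Scaling also shows that $V_\ep(0)$ is bounded by $C2^{h\max(k,l)}$ between vectors of energies at most $2^k$ and $2^l$. Hence $(P+1)^{-\kappa}V_\ep(0)(P+1)^{-\kappa}$ is bounded for $\kappa>h$, and we may take $\kappa<\frac12$.
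\end{proof}

Let $\fF(I)$ be the $C^*$-algebra generated by the Weyl operators and smeared vertex operators supported in a compact interval $I$, and $\cA(I)$ its neutral part. For $I\subset[0,\infty)$ they generate von Neumann algebras $\fF_R$ and $\fM_R$. The algebra $\fM_L$ belongs to the left half-line, and $\fM(x,\infty)$, $\fM(-\infty,x)$ are the translates. We use the following standard facts.
\begin{itemize}
\item[(F1)] If $F,G$ have charges $n,n'$ and $F$ is localized to the right of $G$, then $FG=q^{2nn'}GF$.
\item[(F2)] $\Omega$ is cyclic and separating for $\fF_R$, with $\Delta^{1/2}=D(i\pi)$. The modular conjugation of $\fM_R$ is $\Theta$, up to charge conjugation. For $F\in\fM_R$, $\alpha_x(F)\to\omega_0(F)$ weakly as $x\to\infty$.
\item[(F3)] On $\cH_0$ one has $\fM_L'=\fM_R$. Hence a bounded map $\cH_0\to\cH_n$ which intertwines $\fM_L$ is given by an element of $\fF_R$. By strong additivity \cite{BSM}, $\fM_L\vee\fM_R=\bigoplus_nB(\cH_n)$.
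\item[(F4)] For $F\in\cA([0,\ell])$ and $G\in\fM(x,\infty)$, $|\omega_0(FG)-\omega_0(F)\omega_0(G)|\le C\frac{\ell}{x}\|F\|\|G\|$ \cite{FJ}.
\end{itemize}

\begin{lem}\label{lem:vac}
Let $F\in\cA(I)$. For unit vectors $\Psi\in\cH\otimes\mathcal K$, with $\mathcal K$ any Hilbert space, $\langle\Psi,F\Psi\rangle\to\omega_0(F)$ uniformly as $\int_I\|j^-(x)\Psi\|^2dx\to0$. The same holds for $F\in\fF(I)$ as $\langle\Psi,P\Psi\rangle\to0$.
\end{lem}
\begin{proof}
By adding a compensating charge far from $I$ we may assume $\Psi\in\cH_0\otimes\mathcal K$. There $\int_Ij^{-*}j^-$ is the second quantization of a positive operator. Since $F$ is bounded, we may assume that $\Psi$ lies in its spectral subspace for $[0,\eta]$, with $\eta$ small. For $g\in L^2(I)$, $j^-(g)$ preserves this subspace and has norm at most $\|g\|_2\sqrt\eta$ on it. A neutral monomial in the generators is an integral of operators ${:}e^{ij(g)}{:}$, with $g$ bounded in $L^2(I)$, against an integrable kernel of the form \eqref{eq:corr}. Its expectation is therefore $\omega_0(F)+O(\sqrt\eta)$.

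If $F$ has charge $n\ne0$, choose $f$ equal to $\pi/n$ on $I$ with $\|j(f)\Omega\|$ small. Then $e^{ij(f)}$ anticommutes with $F$, and by the first part it almost fixes $\Psi$.
\end{proof}

\section{The Sine-Gordon model and Wilson lines}\label{sec:model}

\begin{defi}
A module is a Hilbert space $K$ with a self-adjoint operator $N$ with spectrum in $\frac12\mathbb Z$ and bounded operators $E_\pm$ such that $[N,E_\ep]=\ep E_\ep$. It is unitary if $E_+^*=E_-$. Its Wilson line along $[x,x']$ is
\[
W_K(x,x')=\lim\prod_k\Big(1+i\sum_\ep E_\ep V_\ep([x_k,x_{k+1}])\Big),
\]
where the limit is over partitions and $k$ increases from left to right.
\end{defi}

Since $1-h>\frac12$, this is a Young product integral in a Banach algebra \cite{FLM}. It converges in norm, it is the sum of its Dyson series, and it is entire in $E_\pm$. On a short interval $I$ it equals a single factor up to $O(|I|^{2-2h})$. Such errors add up to zero under subdivision, so identities for Wilson lines can be checked to first order. Subdivision also gives
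\begin{equation}\label{eq:growth}
\|W_K(0,x)\|\le2\exp\big(Cx\max_\ep\|E_\ep\|^{1/(1-h)}\big).
\end{equation}
On $\cH_K\doteq\{N=Q\}\subset K\otimes\cH$ we have the group
\[
U_K(x)\doteq W_K(0,x)U(x)=e^{ixP_K},\qquad P_K=P+\sum_\ep E_\ep V_\ep(0).
\]
The generator is the form sum given by Lemma~\ref{lem:V}, as one sees by smearing $V_\ep(0)$ with an approximate identity. For unitary $K$, $W_K$ is unitary and $P_K$ is self-adjoint and bounded below.

The tensor product of two modules has the grading $N+N'$ and the generators
\begin{equation}\label{eq:cop}
E_\ep\otimes q^{-\ep N'}+q^{\ep N}\otimes E'_\ep .
\end{equation}
This product is associative and preserves unitarity. By (F1), the first term times $V_\ep(x)$ commutes with the second term (of either sign $\ep'$) times $V_{\ep'}(x')$ whenever $x>x'$. Therefore
\begin{equation}\label{eq:tensor}
W_{K\otimes K'}=q^{-NN'}W_K\,q^{2NN'}\,W_{K'}\,q^{-NN'}.
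\end{equation}

We now define the model. Let $x=x^0+x^1$ and $y=x^0-x^1$. The free field factorizes, ${:}e^{\pm ia\Phi}{:}=V_\pm(x)\bar V_\pm(y)$, where the bar denotes a second copy of the chiral theory. Fix $\mu>0$. For a double cone $I\times\bar I$, let $G(I\times\bar I)$ be the Wilson line along $I$ of the unitary module $\bar\cH$ with $N=\bar Q$ and $E_\ep=-\mu\bar V_\ep(\bar I)$. The interaction densities commute at spacelike distances, so ordering them by $x$ is the same as ordering them in time. Thus $G^*$ is the sum of the $S$-matrix series of \cite{BR} for the interaction
\[
\mu\int_{I\times\bar I}(V_+\bar V_++V_-\bar V_-)\,dx\,dy .
\]
In particular $G$ is symmetric in the two chiralities and factorizes causally.

Bogoliubov's formula gives the interacting currents on the light rays of the double cone $I\times\bar I=[x_0,x_1]\times[y_0,y_1]$:
\[
\Ad G(I\times[y_0,y])(\cA(I)),\quad y\in\bar I,\qquad\qquad \Ad G([x_0,x]\times\bar I)(\bar\cA(\bar I)),\quad x\in I .
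\]
Let $\fA(I\times\bar I)$ be the $C^*$-algebra which they generate. For double cones $\mathcal O\subset\mathcal O'$, conjugation with the $G$ of the part of $\mathcal O'\setminus\mathcal O$ in the past of $\mathcal O$ embeds $\fA(\mathcal O)$ into $\fA(\mathcal O')$. The inductive limit $\fA$ is the usual algebraic adiabatic limit, cf.\ \cite{BFR}. It is the local, Poincar\'e covariant net of the interacting current $\partial_\nu\Phi$, without any cutoff. Every light ray carries a copy of the algebras $\cA(I)$.

\begin{thm}\label{thm:main}
Let $0<a^2<8\pi/3$ and $\mu>0$.
\begin{itemize}
\item[(i)] There is exactly one state $\omega$ on $\fA$ whose restriction to every light ray is $\omega_0$. It is Poincar\'e invariant and satisfies the spectrum condition. Its GNS vector is cyclic for the algebra of any single light ray.
\item[(ii)] There is $m>0$ such that the spectrum of the mass operator is contained in
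\[
\{0\}\cup\{m\}\cup[2m\cos\tfrac{\pi\xi}2,\infty).
\]
Here $0$ is a simple eigenvalue and $m$ is an eigenvalue.
\item[(iii)] The eigenspace of $m$ contains an irreducible subspace $\fh_B\cong L^2(\R,d\theta)$ with the following property. For every $n$ and every wave function $f\in L^2(\theta_1>\dots>\theta_n)$ of $n$ particles from $\fh_B$, the Haag-Ruelle wave operators satisfy
\[
\Wi f=\Wo\Big(\prod_{k<l}S(\theta_k-\theta_l)\,f\Big),
\]
with $S$ given by \eqref{eq:S}.
\end{itemize}
\end{thm}

\section{Jost operators}\label{sec:jost}

This section concerns the free chiral field only. For $t\in\C$ let $K(t)=\C^2$ with
\[
N=\tfrac12\sigma^z,\qquad E_\pm=\lambda(t)\sigma^\pm,\qquad \lambda(t)=\sqrt{2\mu\sin\pi h}\;e^{-(1-h)t}.
\]
Note that $\lambda(t+i\gamma)=q^{-1/2}\lambda(t)$ and $\lambda(t+i\frac\pi2+i\gamma)=-i\lambda(t)$. For real $s$,
\begin{equation}\label{eq:dil}
D(s)U_{K(t)}(x)D(-s)=U_{K(t+s)}(e^sx),
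\end{equation}
and likewise for tensor products. For $n=2,3$ let $K_n(t)$ be the space of symmetric tensors in
\[
K(t+i(n-1)\gamma)\otimes K(t+i(n-3)\gamma)\otimes\dots\otimes K(t-i(n-1)\gamma).
\]
By the appendix it is a submodule, which for real $t$ is unitary with respect to a suitable scalar product. The unitarity of $K_3$ is the reason for the condition $h<\frac13$.

\begin{defi}
Let $K$ be finite dimensional, with a basis in which $N={\rm diag}(n_i)$. A Jost operator with exponent $p\in\C$ is a column $\psi=(\psi_i)$, with $\psi_i\in\fF_R$ of charge $n_i$, such that $W_K(0,x)\alpha_x(\psi)=e^{-ipx}\psi$ for $x\ge0$.
\end{defi}

A Jost operator maps $\cH_0$ to $\cH_K$ and satisfies $U_K(x)\psi=e^{-ipx}\psi U(x)$. From \eqref{eq:tensor} and (F1) we obtain
\begin{equation}\label{eq:peel}
W_{K\otimes K'}(0,x)\,q^{-NN'}\alpha_x(\psi)=e^{-ipx}q^{-NN'}\psi\,W_{K'}(0,x).
\end{equation}
So $\psi\odot\psi'\doteq q^{-NN'}\psi\psi'$ is a Jost operator for $K\otimes K'$, and the exponents add. If $\psi$ is unitary, every Jost operator for $K\otimes K'$ has this form.

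\begin{lem}\label{lem:jost}
Let $K$ be unitary and let $\Xi$ be a unit vector with $P_K\Xi=-p\,\Xi$. Then $F\Omega\mapsto F\Xi$ defines an isometry $\psi$ for $F\in\fM_L$ and an isometry $\psi^L$ for $F\in\fM_R$. Both intertwine $e^{-ipx}U(x)$ with $U_K(x)$, and $\psi$ is a Jost operator. The function $D(t)\psi D(-t)$ has a bounded, strongly continuous extension to $-\pi\le\Im t\le0$, which is analytic inside.
\end{lem}
\begin{proof}
For $F\in\fM_R$ and $x\ge0$ we have $\Ad U_K(x)(F)=\alpha_x(F)$. By (F2), $\langle\Xi,F\Xi\rangle=\omega_0(F)$, and similarly on $\fM_L$. This gives the isometries. The intertwining relations hold on the dense sets used to define them, and $\psi_i\in\fF_R$ by (F3). Decomposing $F\in\fF_R$ according to charge gives $\|F\psi_i\Omega\|\le\|F\Omega\|$. Hence $\psi_i\Omega\in\fF_R'\Omega$, that is, $D(-i\pi)\psi_i\Omega\in\fF_R\Omega$. The three lines theorem gives the extension.
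\end{proof}

The transition operator $A_K\doteq\psi^*\psi^L$ on $\cH_0$ commutes with $P$ and satisfies
\begin{equation}\label{eq:A}
\langle F'\Omega,A_KF\Omega\rangle=\langle\Xi,F'^*F\,\Xi\rangle,\qquad F\in\fM_R,\ F'\in\fM_L .
\end{equation}
Our main analytic input is the following decay estimate.

\begin{lem}\label{lem:decay}
The spectrum of $P_{K_2(t)}$ for $t=\pm i(\frac\pi2+\gamma)$ lies in a half-plane $\Re z>c>0$. If $W'$ is the Wilson line of $K_2(i\gamma)$ and $Z\in\fF_R$ has charge $n_l$, then
\begin{equation}\label{eq:decay}
\|\Delta^{1/4}W'_{kl}(0,x)\alpha_x(Z)\Omega\|\le Ce^{-cx}\|Z\| .
\end{equation}
\end{lem}
\begin{proof}
The operators in question are $P\mp iB$, where $B=\sum E_\ep V_\ep(0)$ is the symmetric form belonging to $K_2(0)$. Their numerical range lies in $\{\Re z\ge0,\ |\Im z|\le C(1+\Re z)\}$. It therefore suffices to exclude approximate eigenvalues on the imaginary axis.

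Suppose that $\Psi_n$ are normalized approximate eigenvectors. Taking real parts gives $\langle\Psi_n,P\Psi_n\rangle\to0$. Hence $(B-\kappa)\Psi_n\to0$ in the dual of the form domain, for some real $\kappa$, and $U(x)\Psi_n-\Psi_n\to0$ in the form norm. Choose $f\neq0$ such that $B(f)=\int f(x)\alpha_x(B)dx$ raises the energy by an amount in $[1,2]$. Then $B(f)\Psi_n\to0$ in the dual norm. Since these vectors are bounded in the form norm, they tend to zero in $\cH_K$. But Lemma~\ref{lem:vac} and polarization give
\[
\|B(f)\Psi_n\|^2=\|V_+(f)\Omega\|^2\big(\|E_+\Psi_n\|^2+\|E_-\Psi_n\|^2\big)+o(1),
\]
and $E_\pm$ have no common kernel. This is a contradiction.

It follows that the holomorphic semigroup $e^{-x(P-iB)}$ decays exponentially. Apply \eqref{eq:dil} to the vector whose $l$-th component is $Z\Omega$ and continue to $s=i\pi/2$. The vector in \eqref{eq:decay} is then the $(k,l)$ entry of this semigroup applied to $\Delta^{1/4}Z\Omega$, and $\|\Delta^{1/4}Z\Omega\|\le\|Z\|$.
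\end{proof}

Write $W=W_{K(0)}$, and put
\[
X(x)=W(0,x)^*NW(0,x),\qquad s_x=\tfrac12\tr X(x)\in\cA([0,x]).
\]
Charge conjugation gives $\omega_0(s_x)=0$. By part (c) of the appendix, the entries of $X(\ell)-s_\ell$ are multiples of entries of $W'(0,\ell)$. For $x\ge\ell$ we have $X(x)-s_\ell=W(\ell,x)^*(X(\ell)-s_\ell)W(\ell,x)$. Thus (F1) and \eqref{eq:decay} give
\begin{equation}\label{eq:forget}
\big|\omega_0\big((X(x)-s_\ell)_{kl}\,\alpha_x(Z)\big)\big|\le Ce^{-c\ell}\|Z\|,\qquad Z\in\fF_R,\quad x\ge\ell .
\end{equation}

\begin{prop}\label{prop:gs}
$P_{K(0)}$ has a ground state $\Xi$, with energy $-\Lambda<0$. The operators $\psi$ and $\psi^L$ are unitary. In particular, $\Xi$ is the only eigenvector up to a factor.
\end{prop}
\begin{proof}
Let $H=P_{K(0)}=P+B$ and $-\Lambda=\inf{\rm spec}\,H$. If $H\ge0$, then dilations and conjugation with $e^{i\pi N}$ give $P+rB\ge0$ for all real $r$, which is absurd. So $\Lambda>0$.

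\emph{Decay of the spin correlation.} Let $\Psi_n$ be unit vectors with spectral support in $[-\Lambda,-\Lambda+\frac1n]$. Their $P$-expectations are bounded. Along a subsequence, the spectral measures of $H+\Lambda$ in $N\Psi_n$ converge weakly to a measure $\nu$ on $[0,\infty)$. Let $\varpi$ be a weak-$*$ limit point of the corresponding states. It is invariant under $\Ad U_{K(0)}(-x)$, which acts as $\alpha_{-x}$ on $\cA(I)$ for $I\subset(-\infty,0]$ and $x\geq0$. Averaging over long ranges of $x$ and applying Lemma~\ref{lem:vac}, we find that $\varpi=\omega_0$ on these algebras. By the Schwarz inequality and (F3), there are contractions $Z_{kl}\in\fF_R$ such that $\varpi(|k\rangle\langle l|\otimes F)=\omega_0(FZ_{kl})$ for $F\in\fF(I)$ of charge $n_k-n_l$. Since $e^{-ixH}Ne^{ixH}=\alpha_{-x}(X(x))$,
\[
\int e^{ixE}d\nu(E)=\sum_{k,l}n_l\,\omega_0\big(X_{kl}(x)\alpha_x(Z_{kl})\big)=O(e^{-c\ell}+\ell/x)
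\]
by \eqref{eq:forget} and (F4). Taking $\ell=\sqrt x$ gives $\nu([0,E])\le C\sqrt E$.

\emph{Existence.} We use the standard compactness argument, cf.\ \cite{Sp,GLL}. Let $g(k)=i\sqrt{2h/k}$. The space $\cH_{K(0)}$ is $\C^2$ times the Fock space of $\mathsf b(k)=\sa(k)-1_{k\le1}g(k)N$. The operator $\sa(k)-g(k)N$ commutes with $B$. This gives the pull-through formula
\[
\mathsf b(k)\Psi_n=g(k)\Big(1_{k>1}-\frac k{H+\Lambda+k}\Big)N\Psi_n+o(1)
\]
in $L^2$ of any compact subset of $(0,\infty)$. On such subsets the one-particle density matrices therefore converge in trace norm. Large $k$ are controlled by the energy. Small $k$ are controlled in the limit, because $\int_0^1\!\int k(E+k)^{-2}d\nu\,dk<\infty$.

Now replace the state of the modes $k<\delta_n$ in $\Psi_n$ by their Fock vacuum. These modes do not occur in $B$, so the energy increases by at most $h\delta_n/2$. If $\delta_n\to0$ slowly, the one-particle density matrices of the new states converge in trace norm. The states then have a limit point in trace norm. By lower semicontinuity its energy is $-\Lambda$, so a ground state exists.

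\emph{Unitarity.} The projection $\Pi=\psi\psi^*$ satisfies $\Pi=W(0,x)\alpha_x(\Pi)W(0,x)^*$. By part (c) of the appendix, its traceless part is a Jost operator for $K_2(i\gamma)$ with exponent $0$. This vanishes by \eqref{eq:decay}. Hence $\Pi$ is a translation invariant element of $\fM_R$, and $\Pi=1$ by (F2). The claim for $\psi^L$ follows by applying $\Theta$.
\end{proof}

Put $\psi(t)=D(t)\psi D(-t)$. For $-\pi\le\Im t\le0$ this is a nonzero Jost operator for $K(t)$ with exponent $\Lambda e^{-t}$. For real $t$ let $A(t)=A_{K(t)}=D(t)A(0)D(-t)$. It is unitary, it fixes $\Omega$, and
\[
\rho_t(F)\doteq A(t)FA(t)^*=\psi(t)^*F\psi(t)\in\fM_R\qquad(F\in\fM_R).
\]
By \cite{LW}, such a family extends to a strongly continuous family of contractions on $0\le\Im t\le\pi$, analytic inside, and $A(t+i\pi)$ is the image of $A(t)$ under the modular conjugation. Now $\Theta$ exchanges $\psi$ and $\psi^L$, and charge conjugation commutes with $A(t)$. Hence
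\begin{equation}\label{eq:cross}
A(t+i\pi)=A(t)^*,\qquad t\in\R .
\end{equation}

We call $K=K(t_1)\otimes\dots\otimes K(t_n)$ with real $t_k$ a \emph{chain}. It has the unitary Jost operator $\psi_K=\psi(t_1)\odot\dots\odot\psi(t_n)$, and $A_K=\prod_kA(t_k)$. By part (a) of the appendix, permuting the factors gives a unitarily equivalent module. The equivalence maps the Jost operators to each other up to a phase, since the eigenvector is unique. Thus \emph{the $A(t)$ commute}. For a matrix $\sigma$ on $K$ which commutes with $N$, put $s_K(\sigma)=\psi_K^*\sigma\psi_K\in\fM_R$. Then
\begin{equation}\label{eq:spins}
s_{K\otimes K(t)}(\sigma\otimes1)=\rho_t(s_K(\sigma)),\qquad s_{K(t)\otimes K}(1\otimes\sigma)=s_K(\sigma).
\end{equation}
Together with the permutations, this shows that the $s_K(\sigma)$ form a $*$-algebra $\mathcal N$ which is invariant under all $\rho_t$.

\begin{prop}\label{prop:trace}
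There is $\tau>0$ such that, strongly,
\begin{equation}\label{eq:trace}
\lim_{n\to\infty}A(t-\log n)^n=U(\tau e^t),\qquad0\le\Im t\le\pi .
\end{equation}
Moreover, $\mathcal N\Omega$ is dense in $\cH_0$.
\end{prop}
\begin{proof}
Let $s=\psi^*N\psi$, and let $\Pi_T$ be the spectral projection of $P$ on $[0,1/T]$. We first show that there is a real number $\chi$ with
\begin{equation}\label{eq:low}
\|\Pi_T(s\Omega-\chi j(0)\Omega)\|\le CT^{-3/2}\qquad(T\geq1).
\end{equation}
Let $\ell=T^{1/4}$ and $r=s-s_\ell=\alpha_\ell(\psi)^*(X(\ell)-s_\ell)\alpha_\ell(\psi)$. By (F1) and \eqref{eq:forget}, $\omega_0(r\alpha_x(r))=O(e^{-c\ell})$ for $|x|\ge\ell$. Choose a Schwartz function $f$ whose Fourier transform dominates $1_{[0,1]}$ on $[0,\infty)$. By adjusting the transform on the negative axis we can make $f$ vanish to high order at $0$. Then
\[
\|\Pi_Tr\Omega\|^2\le\int f(x)\,\omega_0(r\alpha_{Tx}(r))\,dx=O(T^{-3}).
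\]

Next let $F\in\cA([0,1])$ with $\|F\|\le1$ and $\omega_0(F)=0$. Since $F$ is neutral, $[\sa(k),F]$ is a constant times $k^{-1/2}[j((e^{ik\cdot}-1)g),F]$, where $g$ is a test function equal to $1$ near $[0,1]$. Hence the one-quantum wave function of $F\Omega$ is ${\rm const}\cdot k^{1/2}+O(k^{3/2})$, and $\|\Pi_1\sa(k)\sa(k')F\Omega\|\le C\sqrt{kk'}$. It follows that $\|\Pi_T(F\Omega-\chi_Fj(0)\Omega)\|\le CT^{-2}$ for some $\chi_F$. By scaling, the corresponding error for $s_\ell$ is $C(\ell/T)^2$. This proves \eqref{eq:low} with a coefficient that depends on $T$. Since $\|\Pi_Tj(0)\Omega\|={\rm const}/T$, the coefficients at comparable values of $T$ differ by $O(T^{-1/2})$, and we may replace them by their limit.

Conjugation with $e^{ij(f)}$ multiplies $V_\ep(x)$ by $e^{i\ep f(x)}$. Differentiating, using $[N,E_\ep]=\ep E_\ep$ and integrating by parts, we get for ${\rm supp}f\subset(0,L)$
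\[
[j(f),W(0,L)]=\int f'(x)\,W(0,x)NW(x,L)\,dx .
\]
Hence
\begin{equation}\label{eq:back}
\rho_0(j(f))=j(f)+\int f'(x)\alpha_x(s)\,dx .
\end{equation}
Put $\tau=-\chi$. After a dilation, \eqref{eq:low} and \eqref{eq:back} give
\begin{equation}\label{eq:onequantum}
\|(A(t)-U(\tau e^t))j(f)\Omega\|\le C_f\,e^{3t/2}\qquad(t\to-\infty).
\end{equation}
As $A(t)$ commutes with $U$, \eqref{eq:trace} holds on $j(f)\Omega$ for real $t$. Suppose that $f$ is supported far enough to the right. Then $\rho_{t-\log n}^n(j(f))$ converges to the translate of $j(f)$ on $\fM_L\Omega$, which is a core. The exponentials therefore converge strongly. Since the vectors $e^{ij(f)}\Omega$ are total, \eqref{eq:trace} follows for real $t$. It extends to the strip by \eqref{eq:cross} and the Poisson formula, and this forces $\tau\ge0$.

Suppose $\tau=0$. For a unit vector $\Psi=j(f)\Omega$, the function $1-\langle\Psi,A(\log z)\Psi\rangle$ has nonnegative real part in the upper half-plane. It is $O(|z|^{3/2})$ there, by \eqref{eq:onequantum} and the Phragm\'en-Lindel\"of theorem. By Hopf's lemma it vanishes. Then \eqref{eq:back} makes $s$ a scalar, which contradicts the unitarity of $\psi$.

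Finally, by \eqref{eq:trace}, $\mathcal N''$ is invariant under $\alpha_x$ for $x\ge0$. So it contains $e^{-t}\int f(x)\alpha_x(s_{K(t)}(N))dx$ for ${\rm supp}f\subset(0,\infty)$. By \eqref{eq:low}, these operators converge to $\chi j(f)$ on $\fM_L\Omega$ as $t\to-\infty$. Hence $\mathcal N''=\fM_R$.
\end{proof}

\begin{lem}\label{lem:strong}
For a chain $K$ and $\sigma$ as above, let $X^\sigma(x)=W_K(0,x)^*\sigma W_K(0,x)$. Then $X^\sigma_{kl}(x)\Omega\to\delta_{kl}\,s_K(\sigma)\Omega$ in norm as $x\to\infty$.
\end{lem}
\begin{proof}
Write $s=s_K(\sigma)$. It commutes with $\alpha_x(F)$ for $x\ge0$ and $F\in\psi_K^*\fM_R\psi_K$. These $F$ create a dense set from $\Omega$, because $A_K$ is unitary. For any $F\in\fM_R$ we have $\limsup\|[s,\alpha_x(F)]\Omega\|\le2\|s\|\|F\Omega\|$, by (F2). Hence $[s,\alpha_x(F)]\Omega\to0$ for all $F\in\fM_R$.

Write the components of $\psi_K$ as $v_kF_k$, where $F_k\in\fM_R$ and $v_k\in\fF([0,1])$ is a Weyl operator which depends only on $n_k$. Since $X^\sigma(x)=\alpha_x(\psi_K)s\,\alpha_x(\psi_K)^*$,
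\[
\alpha_x(v_k)^*X^\sigma_{kl}(x)\alpha_x(v_l)\Omega=\alpha_x(F_k)\,s\,\alpha_x(F_l)^*\Omega\to\delta_{kl}\,s\Omega .
\]
By (F1), the unitaries on the left cancel for $k=l$, and they do not change the norm otherwise.
\end{proof}

\begin{prop}\label{prop:fusion}
The functions
\[
A_2(t)=A(t+i\gamma)A(t-i\gamma),\qquad A_3(t)=A(t+2i\gamma)A(t)A(t-2i\gamma),
\]
which are defined near $\Im t=\frac\pi2$, extend to bounded analytic functions on $0<\Im t\le\frac\pi2$. For real $\theta$, $P_{K_2(\theta)}$ has an eigenvector with eigenvalue $-2\Lambda e^{-\theta}\cos\gamma$. Its transition operator is the weak boundary value $A_2(\theta)$.
\end{prop}
\begin{proof}
The vector $\Xi(t_1,\dots,t_n)=\psi(t_1)\odot\dots\odot\psi(t_n)\Omega$ has components in $\fF_R\Omega$. Applying $D(s)$ with $0\le\Im s\le\pi$ continues it analytically to $\{|\Im t_k|<\pi,\ |\Im(t_k-t_l)|<\pi\}$. It remains an eigenvector for the tensor product module. By continuation of \eqref{eq:A},
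\begin{equation}\label{eq:cont}
\langle F'\Omega,A(t_1)\cdots A(t_n)F\Omega\rangle=\langle\Xi(\bar t_1,\dots,\bar t_n),F'^*F\,\Xi(t_1,\dots,t_n)\rangle,\qquad0<\Im t_k<\pi .
\end{equation}
Set $t_k=t+i(n+1-2k)\gamma$. The right side is then analytic and bounded for $0\le\Im t\le\frac\pi2$.

For $\Im t=-\frac\pi2$, consider the antisymmetric component of $\psi(t_k)\odot\psi(t_{k+1})$. It is a Jost operator for the trivial quotient module, with an exponent that is not real. It vanishes, because $\alpha_x$ is isometric. By analyticity, the vector on the right of \eqref{eq:cont} lies in $\cH_{K_n(t)}$ for all $t$ with $|\Im t|\leq\frac\pi2$.

The vector on the left is an eigenvector for the adjoint module, so it defines an eigenfunctional on $\cH_{K_n(t)}$. For real $t$, the right side of \eqref{eq:cont} is thus a matrix element of $F'^*F$ between two eigenvectors of a unitary module. By Lemma~\ref{lem:jost} it is bounded by $C\|F'\Omega\|\|F\Omega\|$, and $C$ is independent of $t$ by \eqref{eq:dil}. The three lines theorem gives the first claim.

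For $F=F'=1$ the matrix element is $1$. It therefore remains to show that all eigenvectors for $K_2(\theta)$ are proportional. Each of them gives, by Lemma~\ref{lem:jost}, a Jost operator for $K_2(\theta-i\gamma)\subset K(\theta)\otimes K(\theta-2i\gamma)$. This has the form $\psi(\theta)\odot\psi'$. The vector $D(2i\gamma)\psi'\Omega$ is an eigenvector for $K(\theta)$, and so it is determined up to a factor.
\end{proof}

\section{The vacuum and the mass spectrum}\label{sec:vac}

On $K(t)$ put $\bar E_\pm=\lambda(-t)\sigma^\mp$, and extend $\bar E_\ep$ to chains by formula \eqref{eq:cop}. Since $\lambda(t)\lambda(-t)=2\mu\sin\pi h$,
\begin{equation}\label{eq:uq}
[\bar E_{\ep'},E_\ep]=i\mu\,\delta_{\ep\ep'}\big(q^{2\ep N}-q^{-2\ep N}\big)
\end{equation}
holds on $K(t)$. It also holds on chains, because the mixed terms in \eqref{eq:cop} commute. For a double cone $I\times\bar I$, let $W$ be the Wilson line of $E$ along $I$. Let $\bar W$ be the Wilson line of $\bar E$ along $\bar I$, formed with $\bar V$. Let $G=G(I\times\bar I)$ and $G_\pm=q^{\pm2N\bar Q}Gq^{\mp2N\bar Q}$. The next lemma is the flatness of the Lax connection.

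\begin{lem}\label{lem:flat}
$WG_+\bar W=\bar WG_-W$.
\end{lem}
\begin{proof}
By the argument for \eqref{eq:tensor}, $WG_+$ and $G_-W$ are the Wilson lines along $I$ with the generators $E_\ep-\mu\bar V_\ep(\bar I)q^{2\ep N}$ and $E_\ep-\mu\bar V_\ep(\bar I)q^{-2\ep N}$, respectively. So it suffices to prove
\[
\big(E_\ep-\mu\bar V_\ep(\bar I)q^{2\ep N}\big)\bar W=\bar W\big(E_\ep-\mu\bar V_\ep(\bar I)q^{-2\ep N}\big).
\]
For short $\bar I$ this holds up to $O(|\bar I|^{2-2h})$, by \eqref{eq:uq}. By (F1), $\bar V_\ep q^{2\ep N}$ commutes with the $\bar W$ of earlier intervals, and $\bar V_\ep q^{-2\ep N}$ with the $\bar W$ of later ones. Hence the errors add under subdivision, and their sum tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
\emph{Existence.} We switch on the interaction in a forward light cone. For $n\in\mathbb N$, the vector $\Omega\otimes\bar\Omega$ defines a state on the algebras of the double cones with past vertex $(-n,-n)$. Extend it to a state $\omega_n$ on $\fA$.

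Fix a ray segment $I\times\{y\}$. After a translation and a boost, the restriction of $\omega_n$ to this segment is, for large $n$, the restriction of
\[
\Psi=G([0,L]\times[0,1])^*\,\Omega\otimes\bar\Omega
\]
to $\cA(I_n)$. Here $I_n=(n+y)(n+I)$, and $L$ is any sufficiently large number. The local energy of Lemma~\ref{lem:vac} is $\eta_n=(n+y)\int_{I_n}\|j^-(x)\Psi\|^2dx$. We have $G^*=U(L)e^{-iLP_K}$ with $K=\bar\cH$, and $P_K$ has expectation zero in $\Omega\otimes\bar\Omega$. By Lemma~\ref{lem:V}, $\langle\Psi,P\Psi\rangle$ is bounded uniformly in $L$. The $I_n$ have bounded overlap, so $\sum_{n\le T}\eta_n/n$ is bounded uniformly in $T$. By Lemma~\ref{lem:vac}, the averages of the $\omega_n$, $n\le T$, with weights proportional to $1/n$ converge to $\omega_0$ on the segment. The other family of rays is treated in the same way. Any weak-$*$ limit point is a state of the required kind.

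\emph{Uniqueness.} Let $\omega$ be such a state. The rays $y=0$ and $x=0$ define isometries $\iota$ and $\bar\iota$ from $\cH_0$ to its GNS space. Let $K=K(t_1)\otimes\dots\otimes K(t_n)$ be a chain, and let $\sigma$ commute with $N$. Apply Lemma~\ref{lem:flat} to $[0,L]\times[-L,0]$, and put $X=W^*\sigma W$ and $\bar X=\bar W\sigma\bar W^*$. Since $\sigma$ commutes with $G_-$,
\[
W^*\bar XW=G_+\bar WX\bar W^*G_+^* .
\]
Take a diagonal entry $(v,v)$ and conjugate it with $q^{-2n_v\bar Q}$. This turns $G_+$ into $G$ and leaves $X_{vv}$ and $\bar X_{vv}$ unchanged. Put $Y=X-X_{vv}1$ and $\bar Y=\bar X-\bar X_{vv}1$. As the two chiralities commute, we obtain
\[
\bar X_{vv}-GX_{vv}G^*=\sum_{k,l}\big(C_{kl}\bar Y_{kl}+C'_{kl}\,GY_{kl}G^*\big)
\]
with contractions $C_{kl}$, $C'_{kl}$. Hence
\[
|\bar X_{vv}-GX_{vv}G^*|^2\le C\sum_{k,l}\big(\bar Y_{kl}^*\bar Y_{kl}+GY_{kl}^*Y_{kl}G^*\big).
\]
Each term on the right belongs to one of the two rays, so its expectation is computed in $\omega_0$.

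Now $X=X^\sigma(L)$. After flipping all spins, $\bar X$ is the image under $\Theta$ of the same object for the chain $\hat K=K(-t_1)\otimes\dots\otimes K(-t_n)$ and the flipped, complex conjugate matrix $\hat\sigma$. As $L\to\infty$, Lemma~\ref{lem:strong} gives
\begin{equation}\label{eq:glue}
\iota\,s_K(\sigma)\Omega=\bar\iota\,\Theta\,s_{\hat K}(\hat\sigma)\Omega .
\end{equation}
By Proposition~\ref{prop:trace}, $\iota$ and $\bar\iota$ have the same range, and the unitary $\bar\iota^*\iota$ does not depend on $\omega$. The same holds for any two intersecting rays. So all rays have the same cyclic subspace, which must be the whole GNS space, and their algebras act on it in a way that does not depend on $\omega$.

Thus $\omega$ is unique, and therefore Poincar\'e invariant. The translations in $x$ and $y$ are generated by the positive operators $P_+=\iota P\iota^*$ and $P_-=\bar\iota P\bar\iota^*$.
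\end{proof}

From now on we identify the GNS space with $\cH_0$ by means of $\iota$. The boosts are the $D(t)$, and the mass operator is $2\sqrt{P_+P_-}$. By locality and (F3), all observables in the right and left wedge belong to $\fM_R$ and $\fM_L$, respectively. By \eqref{eq:spins} and \eqref{eq:glue}, $\bar\iota^*\iota$ carries $A(t)$ to $\Theta A(-t)\Theta$. So $A(t)$ commutes with $P_-$, and
\begin{equation}\label{eq:trace2}
\lim_{n\to\infty}A(t\mp\log n)^n=\exp(\pm i\tau e^{\pm t}P_\pm),\qquad0\le\Im t\le\pi .
\end{equation}
We write
\[
\ff_\gamma(t)=\frac{\sinh t-i\sin\gamma}{\sinh t+i\sin\gamma}\,,\qquad\text{so that}\qquad\ff_\gamma(t+i\gamma)\ff_\gamma(t-i\gamma)=\ff_{2\gamma}(t)=S(t)^{-1}.
\]
Decompose $\cH_0$ as a direct integral over the abelian algebra generated by the $A(t)$. On almost every fibre, $A(t)$ acts as an inner function $u(t)$ on the strip $0<\Im t<\pi$. By \eqref{eq:cross}, $u(\bar t+i\pi)=\overline{u(t)}$. We call $\Im t$ the height of $t$.

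\begin{prop}\label{prop:spec}
There is $m>0$ such that almost every fibre is of one of three kinds.
\begin{itemize}
\item[(a)] $u=1$ and $P_\pm=0$.
\item[(b)] $u(t)=\ff_\gamma(t-\theta)$ and $P_\pm=\frac m2e^{\mp\theta}$ for some real $\theta$.
\item[(c)] The mass is at least $2m\cos\gamma$. Here $u$ has at least four zeros, or two zeros with heights in $[2\gamma,\pi-2\gamma]$.
\end{itemize}
Moreover, a zero of height $\eta<\gamma$ is always accompanied by a zero of height $2\gamma-\eta$.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:fusion}, $u$ continues meromorphically across the real axis. So it has no singular factor at finite boundary points, and the continuation is $u(\bar t)=1/\overline{u(t)}$.

Take $t=i\pi/2$ in \eqref{eq:trace2} and pass to a subsequence of odd $n$ along which the convergence holds almost everywhere. Then $u(\frac{i\pi}2\mp\log n)\to1$, so there is no singular factor at infinity either. Thus $u$ is a Blaschke product, with zeros $\theta_k+i\eta_k$, and Fatou's lemma gives
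\begin{equation}\label{eq:zeros}
\tau P_\pm\ge2\sum_ke^{\mp\theta_k}\sin\eta_k ,
\end{equation}
with equality for finite products. In particular $w\doteq\sum_k\sin\eta_k$ is finite, and the mass is at least $4w/\tau$. Put $m=8\tau^{-1}\sin\gamma$.

A zero of height $\eta$ gives a pole of height $-\eta$, which has to cancel in $A_2$ and $A_3$. If $\eta<\gamma$, then $A_2$ requires a zero of height $2\gamma-\eta$, with the same real part and at least the same multiplicity. Since $w<\infty$, the number of zeros is therefore finite. It is also even. Indeed, the zeros off the middle line come in pairs, and on this line $u$ is real with limit $1$ at both ends. If $\eta<2\gamma$, then $A_3$ requires a zero of height $2\gamma-\eta$ or $4\gamma-\eta$.

If there are no zeros we are in case (a). Otherwise let $\eta$ be the smallest height.
\begin{itemize}
\item If $\eta<\gamma$, there are at least four zeros, and $w\ge2\sin\eta+2\sin(2\gamma-\eta)\ge2\sin2\gamma$.
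\item If $\eta=\gamma$, then either (b) holds, or there are at least four zeros and $w\ge4\sin\gamma$.
\item If $\gamma<\eta<2\gamma$, there is a zero of height $4\gamma-\eta\notin\{\eta,\pi-\eta\}$. So there are at least four zeros, and $w\ge4\sin\gamma$.
\item If $\eta\ge2\gamma$, then $w\ge2\sin2\gamma$.
\end{itemize}
Except in case (b), $w\ge2\sin2\gamma$, and the mass is at least $2m\cos\gamma$.
\end{proof}

This proves Theorem~\ref{thm:main}(ii), except for the claim that case (b) occurs. That claim is part of Proposition~\ref{prop:B} below. The eigenspace of $m$ has the form $\fh=L^2(\R,d\theta;\mathfrak k)$, and the boosts act on it by shifts of the rapidity $\theta$.

\section{The Haag-Ruelle $S$-matrix of the Sine-Gordon model}\label{sec:S}

Fix $\theta\in\R$. Let $\psi_2$ and $\psi_2^L$ be the isometries belonging to $K_2(\theta)$, with exponent $p=2\Lambda e^{-\theta}\cos\gamma$, and write $A_2=A_2(\theta)$. On the fibres, $A_2$ acts as $u(\theta+i\gamma)/\overline{u(\theta+i\gamma)}$, extended by continuity in $\theta$. So it is unitary, and $\psi_2$ and $\psi_2^L$ have the same range. The projection on this range commutes with $\fM_L\vee\fM_R$, hence it is a function of $N$ by (F3). It also commutes with the Wilson line, and thus with $E_\pm$. Therefore \emph{$\psi_2$ is unitary}.

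The module $\sT(\theta)=K(\theta+i\gamma)\otimes K(\theta-i\gamma)$ is spanned by $K_2(\theta)$ and the antisymmetric vector $o$. The quotient by $K_2(\theta)$ is trivial, so
\[
W_{\sT(\theta)}(0,x)\,o=o+c_\theta(x)
\]
with $c_\theta(x)\in K_2(\theta)\otimes\fF([0,x])$. We define
\[
b(x,x')=e^{-ipx}\alpha_x\big(\psi_2^*\,c_\theta(x'-x)\big).
\]
The Jost relation gives $b(x,x')+b(x',x'')=b(x,x'')$. Using $\psi_2^L=\psi_2A_2$, we also find that $A_2^*b(0,x)=e^{-ipx}\alpha_x(\psi^L_2)^*W_{K_2(\theta)}(0,x)^*c_\theta(x)$. This commutes with $\fM(x,\infty)$. Hence
\begin{equation}\label{eq:loc}
b(x,x')\in\fM(x,\infty),\qquad A_2^*\,b(x,x')\in\fM(-\infty,x').
\end{equation}
By additivity,
\[
b(0,x)\Omega=(e^{ix(P_+-p)}-1)\,Y
\]
for a measurable section $Y$ of the direct integral. It is square integrable away from $P_+=p$.

\begin{lem}\label{lem:Y}
$Y$ is not square integrable.
\end{lem}
\begin{proof}
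Suppose that it is, and put $\Upsilon=-\psi_2Y$. Then $o\otimes\Omega+\Upsilon$ is invariant under $U_{\sT(\theta)}$, and $\Upsilon$ is the Ces\`aro limit of $c_\theta(x)\Omega$.

For real $t$, $\|c_t(x)\Omega\|\le2\|Y\|$ by dilation covariance. For $\Im t=\gamma$, the operators $c_t(x)$ are uniformly bounded, by \eqref{eq:tensor} and part (d) of the appendix. By \eqref{eq:growth} and the Phragm\'en-Lindel\"of theorem, $c_t(x)\Omega$ is bounded between the two lines. Let $g$ be a normalized Gaussian. Shifting the contour and taking Ces\`aro limits in $x$, we see that the components of $D(i\gamma)\int g(s)D(s)\Upsilon\,ds$ are created from $\Omega$ by elements of $\fF_R$. Their norms are bounded independently of $g$. So $\Upsilon$ lies in the domain of $D(i\pi+i\gamma)$.

The invariant vector with $o$-component $\Omega$ is unique, since $0$ is not an eigenvalue for $K_2(\theta)$. With \eqref{eq:T} this gives $\Theta\Upsilon=-\Upsilon$. So $\Upsilon$ also lies in the domain of $D(-i\pi-i\gamma)$.

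Let $s=i(\frac\pi2+\gamma)$. By analytic continuation, $o\otimes\Omega+D(\pm s)\Upsilon$ is invariant for $\sT(\theta\pm s)$. By Lemma~\ref{lem:decay} it is the only invariant vector with this $o$-component. The two modules are conjugate under $(-1)^N$, so $D(s)\Upsilon=(-1)^ND(-s)\Upsilon$. The operators $D(\pm s)$ are positive, and only multiples of $\Omega$ are dilation invariant. Hence the invariant vector is $v\otimes\Omega$, with $v=o+{\rm const}\cdot t_0$ in the notation of the appendix. Invariance to first order in $x$ gives $E_+v=E_-v=0$. This contradicts \eqref{eq:T}.
\end{proof}

\begin{prop}\label{prop:B}
For real $t$ there is $d(t)\in\fM_R\cap A_2A(t)\fM_LA(t)^*$ such that
\begin{equation}\label{eq:exch}
A(t)\,b(0,x)\,A(t)^*=\ff_\gamma(t-\theta)\,b(0,x)+d(t)-e^{-ipx}\alpha_x(d(t)).
\end{equation}
We have $p=\frac m2e^{-\theta}$. The component $Y_1(\theta_1)$ of $Y$ on the mass shell is real analytic, except for a simple pole at $\theta_1=\theta$ with residue $\mathsf e\ne0$ in $\mathfrak k$.
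\end{prop}
\begin{proof}
By part (e) of the appendix there is a module map $K(t)\otimes\sT(\theta)\to\sT(\theta)\otimes K(t)$. With respect to $\sT=K_2\oplus\C o$ it has the block form $\big(\begin{smallmatrix}R_1&r\\0&1\end{smallmatrix}\big)$. The Jost operators $\psi'=\psi(t)\odot\psi_2$ and $\psi''=\psi_2\odot\psi(t)$ are unitary, so
\begin{equation}\label{eq:RPsi}
R_1\psi'=u_*(t)\psi''
\end{equation}
with a scalar $u_*(t)$. Let $C'$ and $C''$ be the off-diagonal blocks of the two Wilson lines. The intertwining relation reads
\[
R_1C'+rW_{K(t)}=W_{K_2\otimes K(t)}\,r+C''.
\]
Multiply it by $\psi''^*$ from the left and by $W_{K(t)}(0,x)^*\psi(t)$ from the right. By \eqref{eq:peel}, the first term becomes $u_*(t)b(0,x)$. By \eqref{eq:tensor}, the last one becomes $\rho_t(b(0,x))$. We obtain \eqref{eq:exch} with $u_*(t)$ in place of $\ff_\gamma(t-\theta)$ and with $d(t)=\psi''^*r\psi(t)$. Passing to the left isometries gives the second localization of $d(t)$.

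We next determine $u_*$. Relation \eqref{eq:RPsi} continues to $-\pi<\Im t\le0$. There $\|\psi''\|=\|\psi(t)\|$ is nonzero and depends only on $\Im t$. Hence $u_*$ is meromorphic, with $|u_*|\le C\|R_1\|$. By the appendix, it is bounded at infinity and has at most simple poles, at $\theta-i\gamma$ and $\theta-i(\pi-\gamma)$.

Applying the exchange relation to $\Omega$ gives $(A(t)-u_*(t))Y=-d(t)\Omega$. Since $r$ decays exponentially in $|t|$, the section $\|u-u_*\|_{L^2(\R)}\,Y$ is square integrable. By Lemma~\ref{lem:Y}, there are fibres $u_n\ne1$ with $\|u_n-u_*\|_{L^2(\R)}\to0$. Any such sequence converges uniformly on closed substrips. Its limit is an inner function with boundary values $u_*$, and it equals $1/\overline{u_*(\bar t)}$. So the limit is bounded below at infinity and has at most the simple zeros $\theta+i\gamma$ and $\theta+i(\pi-\gamma)$.

By Hurwitz's theorem, for large $n$ the function $u_n$ has at most two zeros with heights in $[\frac\gamma2,\pi-\frac\gamma2]$, and they are close to these points. A lower zero would be accompanied by a zero of height in $(\frac32\gamma,2\gamma)$, so there is none. By Proposition~\ref{prop:spec}, $u_n=\ff_\gamma(\cdot-\theta_n)$ with $\theta_n\to\theta$. Thus $u_*=\ff_\gamma(\cdot-\theta)$, and $Y$ can fail to be square integrable only on the mass shell, at $\theta_1=\theta$. In particular $\fh\neq0$ and $p=\frac m2e^{-\theta}$.

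Finally, by \eqref{eq:loc} and (F2), the one-particle wave function of $b(0,x)\Omega$ extends analytically to one side of the real axis. After multiplication by $e^{-ixP_+}\ff_{2\gamma}(\theta-\theta_1)^{-1}$ it extends to the other side. So it is real analytic. Hence $Y_1$ has at most a simple pole, and the pole is present by Lemma~\ref{lem:Y}.
\end{proof}

By boost covariance, $Y_1$ depends only on $\theta_1-\theta$, so $\mathsf e$ does not depend on $\theta$. We define the space of the first breather by $\fh_B=L^2(\R)\otimes\mathsf e\subset\fh$.

Since the mass shell is isolated, the Haag-Ruelle wave operators $\Wi$ and $\Wo$ exist as isometries on the Fock space over $\fh$ \cite{Ha}. We need to know that they can be computed with operators localized in wedges, cf.\ \cite{BBS,Du}. Let $\fM_R[T,v]$ and $\fM_L[T,v]$ be the translates of $\fM_R$ and $\fM_L$ by $(x^0,x^1)=(T,vT)$. Below, all families of operators have polynomially bounded norms, and $\approx$ means equality up to $O(|T|^{-\infty})$.

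Let $f\in C_c^\infty(\R)$, and write $b_\theta$ for $b$. The one-particle part of $\int f(\theta)b_\theta(-L,L)\Omega\,d\theta$ is
\[
\int f(\theta)\,2i\sin\!\big(\tfrac m2L(e^{-\theta_1}-e^{-\theta})\big)\,Y_1\,d\theta=-2\pi i\,f(\theta_1)\,\mathsf e+O(L^{-\infty}),
\]
locally uniformly in $\theta_1$. For $A_2(\theta)^*b_\theta$ the same holds up to the sign $\ff_{2\gamma}(0)=-1$. We smear these operators in spacetime so as to remove the spectrum off the mass shell. Then we integrate them against a Klein-Gordon wave packet at time $T$, with $L=\sqrt{|T|}$. Suppose that the velocities of $f$ lie in $(v_-,v_+)$. By \eqref{eq:loc} and the usual stationary phase estimate, for $T\to\infty$
\begin{equation}\label{eq:reg}
f\otimes\mathsf e\approx Z_T\Omega\approx Z'_T\Omega\qquad\text{with }Z_T\in\fM_R[T,v_-],\quad Z'_T\in\fM_L[T,v_+].
\end{equation}

\begin{lem}\label{lem:HR}
Let $f\in C_c^\infty(\theta_2>\dots>\theta_n)$ be a wave function of breathers with velocities below $v$, and let $\Psi=\Wo f$.
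\begin{itemize}
\item[(a)] There are $F_T\in\fM_L[T,v]$ with $F_T\Omega\approx\Psi$ as $T\to\infty$.
\item[(b)] Let $v'>v$, $Z_T\in\fM_R[T,v']$ and $Z_T\Omega\approx\zeta\in\fh$, where $\zeta$ has velocities above $v'$. Then $Z_T\Psi\approx F_T\zeta\approx\Wo(\zeta\otimes f)$.
\item[(c)] On $\Wo(\zeta\otimes f)$, $A(t)$ multiplies the wave function by $\prod_k\ff_\gamma(t-\theta_k)$.
\end{itemize}
The same holds for $\Wi$ and $T\to-\infty$, with left and right exchanged.
\end{lem}
\begin{proof}
We use induction on $n$, starting from $\Psi=\Omega$. Assume (a). For large $T$, $F_T$ commutes with $Z_T$ and $Z_{T+1}$. Hence $Z_T\Psi\approx F_T\zeta\approx Z_{T+1}\Psi$, and $Z_T\Psi$ converges rapidly. By exponential clustering \cite{Fr}, the limit has the same norm as $\Wo(\zeta\otimes f)$. For the same reason it has the same scalar products with the Haag-Ruelle states that approximate this vector. This proves (b).

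We have $A(t)Z_T\Psi=(A(t)Z_TA(t)^*)A(t)\Psi$, and $\Ad A(t)$ preserves $\fM_R[T,v']$. So (c) follows from (b) and the induction hypothesis.

For a product wave function with one more breather, (a) holds with $F_TZ'_T$, by \eqref{eq:reg}. A general smooth wave function is a rapidly convergent sum of products, by a partition of unity and Fourier series. The constants grow only polynomially in the Fourier index, so (a) holds in general. For incoming states one uses $A(t)^*$, which preserves left wedges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Let $\Sigma_n=\prod_{k<l}\ff_{2\gamma}(\theta_k-\theta_l)$. We show by induction that $\Wo=\Wi\Sigma_n$ on $n$ breathers. The case $n=1$ is trivial. Let $f\in C_c^\infty(\theta_2>\dots>\theta_n)$ and
\[
\Psi=\Wo f=\Wi(\Sigma_{n-1}f).
\]
Let $\theta$ be larger than all rapidities in the support of $f$.

Smear $b(0,1)$ in spacetime with a Schwartz function whose Fourier transform is supported close to the point of rapidity $\theta$ on the mass shell and does not vanish there. Call the result $Z$. By Proposition~\ref{prop:B}, $\zeta=Z\Omega$ is a smooth one-particle wave function, and $\zeta(\theta)$ is a nonzero multiple of $\mathsf e$. Put $\kappa=\frac m2e^{-\theta_1}-p$ and
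\[
B_L=\int_{-L}^Le^{-ipx}\alpha_x(Z)\,dx .
\]
We compute $B_L\Psi$ in two ways.

\emph{Locality.} Let $x\to+\infty$ and $T=x/4$. Up to rapidly decreasing errors, $\alpha_x(Z)$ commutes with the operator $F_T$ of Lemma~\ref{lem:HR}. So $\alpha_x(Z)\Psi\approx F_TU(x)\zeta$. The wave packet $U(x)\zeta$ starts to the right of the origin and is faster than the particles in $\Psi$. Integrating $Z$ against the corresponding Klein-Gordon solution therefore gives operators as in Lemma~\ref{lem:HR}(b) at all later times, with bounds that are uniform in $x$. Hence
\[
e^{-ipx}\alpha_x(Z)\Psi=\Wo(e^{i\kappa x}\zeta\otimes f)+O(x^{-\infty}),\qquad x\to+\infty .
\]
For $x\to-\infty$ we apply the mirror argument to $A_2^*Z$, which is almost localized in a left wedge by \eqref{eq:loc}. Multiplying by $A_2$ and using Lemma~\ref{lem:HR}(c), we get
\[
e^{-ipx}\alpha_x(Z)\Psi=\Wi(e^{i\kappa x}\zeta\otimes f')+O(|x|^{-\infty}),\qquad f'=\prod_{l\ge2}\ff_{2\gamma}(\theta-\theta_l)\,\Sigma_{n-1}f .
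\]

Let $\Pi_\delta$ be the joint spectral projection of the $A(t)$ on the compact set of functions $\prod_{k=1}^n\ff_\gamma(\cdot-\theta_k)$ with $\theta_1\in{\rm supp}\,\zeta$, $|\theta_1-\theta|\ge\delta$ and $(\theta_2,\dots,\theta_n)\in{\rm supp}f$. Let $\zeta_\delta=1_{|\theta_1-\theta|\ge\delta}\,\zeta/\kappa$. Integration over $x$ and the Riemann-Lebesgue lemma give
\begin{equation}\label{eq:weak}
\Pi_\delta B_L\Psi\ \rightharpoonup\ i\Wo(\zeta_\delta\otimes f)-i\Wi(\zeta_\delta\otimes f')+\Pi_\delta\Psi_0\qquad(L\to\infty).
\end{equation}
Here the vector $\Psi_0$ is the integral of the error terms. It does not depend on $\delta$.

\emph{The exchange relation.} By \eqref{eq:exch},
\begin{equation}\label{eq:syl}
A(t)B_L-\ff_\gamma(t-\theta)B_LA(t)=\Big(\int_{-L}^{1-L}-\int_L^{L+1}\Big)e^{-ipx}\alpha_x(\tilde d(t))\,dx\;A(t),
\end{equation}
where $\tilde d(t)$ is $d(t)$ smeared in the same way as $Z$. By its two localizations and (F2), $\alpha_x(d(t))$ has translation invariant weak limits as $x\to\pm\infty$. The smearing function has integral zero. So the right side of \eqref{eq:syl} tends weakly to zero.

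The spectral set of $\Pi_\delta$ is disjoint from $\ff_\gamma(\cdot-\theta)$ times the spectral set of $\Psi$. By compactness we can cut both sets into finitely many pieces with the following property. For each pair of pieces there is a real $t$ such that the values of $u(t)$ on the first piece and of $\ff_\gamma(t-\theta)u(t)$ on the second lie in disjoint closed discs. On the corresponding block, \eqref{eq:syl} is solved for $B_L$ by a contour integral of resolvents. It follows that $\Pi_\delta B_L\Psi\rightharpoonup0$.

\emph{Conclusion.} Comparing with \eqref{eq:weak}, we see that $\|\Wo(\zeta_\delta\otimes f)-\Wi(\zeta_\delta\otimes f')\|$ stays bounded as $\delta\to0$. It remains bounded if we replace $\zeta/\kappa$ by its pole part near $\theta$, and $f'$ by $\Sigma_nf$.

Let $\mathcal D=\Wo-\Wi\Sigma_n$ on $L^2(\theta_1>\dots>\theta_n)$. By Lemma~\ref{lem:HR}(c), $\mathcal D^*\mathcal D$ commutes with the functions $\prod_k\ff_\gamma(t-\theta_k)$, and these separate points. So it is the multiplication by a function $g\ge0$. We have shown that
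\[
\int_{|\theta_1-\theta|<\delta_0}\frac{d\theta_1}{(\theta_1-\theta)^2}\int g\,|f|^2\,d\theta_2\cdots d\theta_n<\infty
\]
for every admissible $\theta$ and some $\delta_0>0$. The inner integral therefore vanishes at all of its Lebesgue points in this range. As $f$ is arbitrary, $g=0$. Since $\Sigma_n^{-1}=\prod_{k<l}S(\theta_k-\theta_l)$, the theorem follows.
\end{proof}

\section{Conclusion and outlook}

Starting from the convergent local $S$-matrix, we have constructed the vacuum of the Sine-Gordon model for $a^2<8\pi/3$ and computed the scattering of any number of first breathers. The interaction entered only through the existence of the state and through the flatness relation of Lemma~\ref{lem:flat}. The remaining input comes from the free current on one light ray.

The result does not cover the whole conjectured solution. We have not treated solitons or higher breathers, and we have not proved asymptotic completeness. Nor have we shown that $\fh_B$ exhausts the lowest mass shell, although we expect this. The bound $2m\cos\frac{\pi\xi}2$ in Theorem~\ref{thm:main} is the predicted mass of the second breather, so it should be sharp.

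The first breather is expected to exist up to $a^2=4\pi$. To reach this value one would need a substitute for the module $K_3$ in Proposition~\ref{prop:spec}. Longer indecomposable modules are natural candidates for creating the higher breathers. Solitons should correspond to zeros of $u$ on the middle line of the strip.

\begin{appendix}
\section{Calculations}

\noindent\textbf{(a) Two spins.} In $K(t_1)\otimes K(t_2)$ let $\lambda_k=\lambda(t_k)$, $t_0=(|{+-}\rangle+|{-+}\rangle)/\sqrt2$ and $o=(|{+-}\rangle-|{-+}\rangle)/\sqrt2$. Put $a_\pm=\lambda_1q^{1/2}\pm\lambda_2q^{-1/2}$ and $a'_\pm=\lambda_2q^{1/2}\pm\lambda_1q^{-1/2}$. Then \eqref{eq:cop} gives
\[
\sqrt2E_\pm|{\mp\mp}\rangle=a_+t_0\pm a_-o,\qquad\sqrt2E_\pm t_0=a'_+|{\pm\pm}\rangle,\qquad\sqrt2E_\pm o=\pm a'_-|{\pm\pm}\rangle .
\]
Let $R$ fix $|{\pm\pm}\rangle$ and multiply $t_0$ and $o$ by $a'_+/a_+$ and $a'_-/a_-$. It is a module map to $K(t_2)\otimes K(t_1)$, and it is unitary for real $t_k$. With $[w]=w-w^{-1}$ and $w=\lambda_1/\lambda_2$, it is the six-vertex matrix
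\[
R(w)|{\pm\mp}\rangle=\frac{[q]}{[wq]}|{\pm\mp}\rangle+\frac{[w]}{[wq]}|{\mp\pm}\rangle .
\]
In $\sT(t)$ we have $\lambda_{1,2}=q^{\mp1/2}\lambda$ with $\lambda=\lambda(t)$, and so
\begin{equation}\label{eq:T}
E_\pm|{\mp\mp}\rangle=\sqrt2\lambda\,t_0,\quad E_\pm t_0=\sqrt2\lambda\cos\pi h\,|{\pm\pm}\rangle,\quad E_\pm o=\pm i\sqrt2\lambda\sin\pi h\,|{\pm\pm}\rangle .
\end{equation}

\medskip\noindent\textbf{(b) The modules $K_2$ and $K_3$.} By \eqref{eq:T}, symmetric tensors form submodules. A module with one-dimensional weight spaces is determined by the products of the entries of $E_+$ and $E_-$ between adjacent weights, as long as these are nonzero. It is unitary for a suitable scalar product if the products are positive. For $K_2(t)$ both products are $2\lambda^2\cos\pi h$. Put $(n)=\sin n\pi h/\sin\pi h$. For $K_3(t)$ the two outer products are $\sum_k\lambda_k^2=(3)\lambda^2$. From $E_\pm^3|{\mp\mp\mp}\rangle=(2)(3)\lambda^3|{\pm\pm\pm}\rangle$ we find that the middle one is $(2)^2\lambda^2$. All of them are positive for real $t$ and $h<\frac13$.

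\medskip\noindent\textbf{(c) The adjoint action.} Let $M$ be a $2\times2$ matrix whose $(k,l)$ entry has charge $n_k-n_l$. Consider $M\mapsto WMW^*$, with $W=W_{K(0)}$ to the left of the entries of $M$. By (F1), to first order and hence exactly, this map is the Wilson line of the action
\[
\sigma\mapsto E_\ep\sigma-q^{2\ep n}\sigma E_\ep\qquad\text{for }[N,\sigma]=n\sigma .
\]
The unit matrix is annihilated. Modulo the unit matrix, $\sigma^z\mapsto\mp2\lambda\sigma^\pm$ and $\sigma^\pm\mapsto\mp\frac12\lambda(1+q^{-2})\sigma^z$. The products are $2q^{-1}\lambda^2\cos\pi h$, so the quotient is $K_2(i\gamma)$. For $M\mapsto W^*MW$, with $W$ to the right of the entries, one finds the right action $\sigma\mapsto\sigma E_\ep-q^{2\ep n}E_\ep\sigma$. It has the same products.

\medskip\noindent\textbf{(d) Reversing the order.} In the Dyson series of an entry of $W_{K(t)}$ the charges $\ep_k$ alternate. For $x_1<\dots<x_n$, (F1) gives
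\[
V_{\ep_1}(x_1)\cdots V_{\ep_n}(x_n)=q^{\,n-(\sum\ep_k)^2}\,V_{\ep_n}(x_n)\cdots V_{\ep_1}(x_1).
\]
If $\Im t=2\gamma$, then $q\lambda(t)$ is real. Each entry is then, up to a phase, the adjoint of an entry of a unitary Wilson line. So it has norm at most $1$.

\medskip\noindent\textbf{(e) The fused $R$-matrix.} Let $w=\lambda(t)/\lambda(\theta)$ and $w_\pm=wq^{\pm1/2}$. The map used in Proposition~\ref{prop:B} is
\[
\frac{[w_+]}{[w_-]}\,R_{23}(w_-)R_{12}(w_+).
\]
Using $[w_+]^2-[q]^2=[w_+q][w_-]$, one checks on the vectors $|+\rangle\otimes v$, $v\in\{|{++}\rangle,t_0,|{--}\rangle\}$, that the image has no $o$-component. The vector $|{++-}\rangle$ shows that the map induces the identity on the quotient. The remaining vectors follow by flipping all spins. The poles come from the simple zeros of $[w_-]$ and $[w_+q]$. They lie at $t=\theta-i\gamma$ and $t=\theta+3i\gamma$, modulo $i(\pi+2\gamma)$. As $w^{\pm1}\to\infty$, the map is bounded and its off-diagonal block is $O(|w|^{\mp1})$.
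\end{appendix}

\end{document}
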